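\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\IR}{\mathbb R}
\newcommand{\IH}{\mathbb H}
\newcommand{\IE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral bands on hyperbolic space]{The Bergman projection and the spectral bands of periodic Schr\"odinger operators on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Periodic Schr\"odinger operator, hyperbolic space, flat band, Bergman projection, von Neumann dimension}
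\subjclass[2020]{58J50, 35J10, 35P05, 46L10}

\begin{document}

\begin{abstract}
Let $n\ge 4$ and let $q$ be a bounded real potential on hyperbolic $n$-space which is invariant under a lattice. For a cocompact lattice the spectrum of $-\Delta+q$ is known to be a locally finite union of closed intervals.

We prove that none of these intervals is a single point. More generally, for any lattice the spectrum has no isolated point. The same holds for the Laplacian of any cocompactly periodic metric which is conformal to the hyperbolic one.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The spectrum of a Schr\"odinger operator on $\IR^n$ with a periodic potential is a union of closed intervals, called bands. By a classical theorem of Thomas~\cite{Th} the operator has no eigenvalues, and in particular no band collapses to a point. His proof twists the operator with non-unitary characters of the period lattice and lets them tend to infinity. We refer to~\cite{Ku} for a survey.

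Periodic operators with a non-abelian group of periods were studied by Kobayashi--Ono--Sunada~\cite{KOS}, Sunada~\cite{Su} and Br\"uning--Sunada~\cite{BrS}. The basic case is $-\Delta+q$ on hyperbolic space $\IH^n$, with $q$ invariant under a cocompact lattice. It follows from~\cite{BrS,Su} and Kasparov's work~\cite{Ka} that the spectrum is again a locally finite union of closed intervals. These results allow an interval to be a point, and whether Thomas's theorem survives in this setting has been an open problem since. His method does not apply, because the characters of the lattice do not control its regular representation.

Degenerate bands do occur for closely related operators. Examples are the Landau levels on $\IH^2$~\cite{Com}, the harmonic forms of middle degree on $\IH^{2k}$~\cite{Do}, and periodic operators on trees~\cite{Ao}. In the positive direction, Nachmias~\cite{Na} recently showed that the adjacency operators of regular tilings of $\IH^2$ have no eigenvalues. We know of no earlier result which excludes degenerate bands for general periodic potentials in the dimensions considered here.

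\begin{theorem}\label{the:main}
Let $n\ge 4$, let $\Gamma$ be a lattice of isometries of $\IH^n$, and let $q\in L^\infty(\IH^n)$ be real and $\Gamma$-invariant. Then the spectrum of $-\Delta+q$ on $L^2(\IH^n)$ has no isolated point.
\end{theorem}

The lattice may be cocompact or not, and arithmetic or not. There is no assumption on the size or the regularity of $q$, or on the energy.

\begin{corollary}\label{cor:conformal}
Let $g$ be a smooth metric on a closed hyperbolic manifold of dimension $n\ge4$ which is conformal to the hyperbolic metric, and let $q$ be a bounded real function on this manifold. Then every band of $-\Delta_g+q$ on the universal covering has positive length.
\end{corollary}

This settles the problem of degenerate bands for $n\ge4$. It is not the full analogue of Thomas's theorem: eigenvalues which are not isolated in the spectrum are not excluded. We make no claim for $n\le3$.

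The proof is by contradiction. Suppose that $0$ is isolated in the spectrum. The orthogonal projection onto the $L^2$-solutions in a half-space induces an operator $\Pi$ on the bounding hyperplane, which is almost a projection at high frequency. A count of von Neumann dimensions shows that both $\Pi$ and $1-\Pi$ occupy a positive proportion of the frequencies of size $K$. On the other hand, an isometry pushes the half-space into itself. Averaging the resulting variation over all translates of the potential shows that $\Pi$ almost commutes with functions and with the Laplacian. Hence the symbol of $\Pi$ is an indicator function with square-integrable derivatives. Such a function is constant, which contradicts the count.

Several ingredients are adapted from elsewhere. Lemma~\ref{lem:variation} is a weak form of Hadamard's variational formula for the Bergman kernel~\cite{BS}. The idea of averaging an equation of Riccati type over the translates of the potential comes from the one-dimensional theory of Johnson--Moser~\cite{JM} and Kotani~\cite{Ko}. Lemma~\ref{lem:count} combines a dimension count with quantitative unique continuation, as Bourgain--Klein~\cite{BK} do, and its estimate is in the style of Agmon--Nirenberg~\cite{AN}. The compactness step in Lemma~\ref{lem:zero-one} is an elementary case of velocity averaging~\cite{GLPS}.

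\subsection*{Conventions and notations}
We put $X=\IH^n$ and $m=n-1\ge3$. Inner products are linear in the first variable. The letters $C$ and $c$ denote positive constants which may depend on $n$, $\Gamma$, $q$ and on fixed test functions, but not on the parameters $\omega$ and $K\ge1$ introduced below. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\section{Review of covariant operators and of harmonic analysis on a hyperplane}

\subsection{The translates of the potential}
After passing to a subgroup of index at most two, $\Gamma$ lies in $G=SO_0(n,1)$. Let $\Omega=G/\Gamma$ and let $\IE$ denote integration with respect to the invariant probability measure. For $\omega=g\Gamma$ put $q_\omega(x)=q(g^{-1}x)$ and $H_\omega=-\Delta+q_\omega$. These operators are self-adjoint on $H^2(X)$, have $C_c^\infty(X)$ as a core, and are unitarily equivalent to each other. We usually drop $\omega$ from the notation.

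\emph{Until the end of the proof of Theorem~\ref{the:main} we assume that $0$ is an isolated point of the spectrum.} Then $\cE=\ker H$ is non-zero. Let $P$ be the orthogonal projection onto $\cE$. There is an operator $Q\colon L^2(X)\to H^2(X)$, bounded uniformly in $\omega$, with $QP=0$ and $HQ=QH=1-P$.

Interior elliptic regularity gives for every solution of $Hu=0$ in a ball $B(x,r)$
\begin{equation}\label{eq:interior}
|u(x)|+|\nabla u(x)|\le C_r\|u\|_{L^2(B(x,r))}.
\end{equation}

Fix a totally geodesic hyperplane $Y\cong\IH^m$ and a point $o\in Y$. Let $L=SO_0(m,1)$ be the identity component of the stabilizer of $Y$.

\begin{lemma}[Spectral gap]\label{lem:gap}
There is a compact set $L_0\subseteq L$ such that for all $f\in L^2(\Omega)$
\[
\|f-\IE f\|\le C\sup_{l\in L_0}\|f\circ l-f\|.
\]
\end{lemma}

\begin{proof}
The representation of $G$ on the functions of mean zero has no almost invariant vectors~\cite{Be}. For a connected non-compact simple Lie group with finite center this implies that some tensor power is weakly contained in the regular representation~\cite{Cow,Mo}. The latter property passes to the closed subgroup $L$. Since $L$ is not amenable, it has no almost invariant vectors either.
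\end{proof}

\subsection{Coordinates}
We identify $X$ with $(-\pi/2,\pi/2)\times Y$, with the metric $\cos^{-2}t\,(dt^2+g_Y)$. Here $1/\cos t=\cosh d(\cdot,Y)$, and $L$ acts on the second factor. Put
\[
D=\{t>0\},\qquad D'=\{t<0\},\qquad \rho=\tfrac{m-1}2,\qquad \Lambda=(9-\rho^2-\Delta_Y)^{1/2}\ge3 .
\]
We use the norm $\|\Lambda^sf\|$ on $H^s(Y)$, and write $1_{\le K}$, $1_{>K}$ and so on for spectral projections of $\Lambda$. In these coordinates we represent a function $u$ by $v=(\cos t)^{-(n-2)/2}u$, viewed as a function of $t$ with values in $L^2(Y)$. The transformation law of the conformal Laplacian gives
\begin{equation}\label{eq:ode}
\|u\|^2=\int\frac{\|v(t)\|^2}{\cos^2t}\,dt,\qquad H=\cos^2t\,(-\partial_t^2+\Lambda^2+V),
\end{equation}
where $V=\cos^{-2}t\,\bigl(q+\frac{n(n-2)}4\bigr)-9$. The value and the normal derivative of $u$ on $Y$ are $\gamma_0u=v(0)$ and $\gamma_1u=\partial_tv(0)$. They map $H^2(X)$ boundedly to $H^{3/2}(Y)$ and $H^{1/2}(Y)$.

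\subsection{The trace per unit area}
Consider Hilbert spaces of the form $L^2(Y;\mathfrak h)$, such as $L^2(Y)$, $L^2(D)$ and $L^2(X)$. A \emph{covariant operator} between two of them is a measurable, uniformly bounded family $S=(S_\omega)$ with $S_{l\omega}=lS_\omega l^{-1}$ for $l\in L$. For positive $S$ and real $0\ne\psi\in C_c^\infty(Y)$ put
\[
\tau(S)=\IE\tr(\psi S\psi)\Big/\int_Y\psi^2 .
\]
This does not depend on $\psi$. Since $L$ is unimodular, $\tau$ is a faithful normal semifinite trace, see~\cite{Con}. The norm $\|S\|_2=\tau(S^*S)^{1/2}=\|S^*\|_2$ comes from an inner product and satisfies $\|S'SS''\|_2\le\|S'\|\,\|S\|_2\|S''\|$.

A \emph{covariant subspace} $W$ is the range of a covariant orthogonal projection, and $\dim W$ is the trace of this projection. For every covariant $S$ we have
\begin{equation}\label{eq:rank}
\dim W=\dim(W\cap\ker S)+\dim\overline{SW},
\end{equation}
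\begin{equation}\label{eq:below}
\|S\|_2^2\ge c^2\dim W\quad\text{if }\|Sx\|\ge c\|x\|\text{ on }W.
\end{equation}

\subsection{The spherical transform}
For the facts recalled here see~\cite[Chapter~IV]{He}. We have $\tau(f(\Lambda))=\int f\,d\mu$, where the Plancherel measure $\mu$ on $[3,\infty)$ satisfies $\mu([3,K])\sim c_mK^m$. Since $m\ge3$, this gives
\begin{equation}\label{eq:weyl}
\|1_{\le K}\Lambda^{-1}\|_2^2\le CK^{m-2}.
\end{equation}
The map $f\mapsto f(\Lambda)\delta_o$ is an isometry from $L^2(\mu)$ onto the radial functions in $L^2(Y)$. For a covariant $S$ on $L^2(Y)$ and bounded real $f_1,f_2\in L^2(\mu)$,
\begin{equation}\label{eq:diag}
\IE\langle Sf_1(\Lambda)\delta_o,f_2(\Lambda)\delta_o\rangle=\tau\bigl(S\,(f_1f_2)(\Lambda)\bigr),
\end{equation}
and this is at most $\|S\|\int|f_1f_2|\,d\mu$ in absolute value. Throughout we put
\[
a(y)=\cosh d(o,y),\qquad h(\lambda)=(1+\lambda^2/K^2)^{-n},
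\]
and we also write $h$ for $h(\Lambda)$.

\begin{lemma}\label{lem:cosh}
Let $f(\lambda)=\lambda^{-1/2}h(\lambda)$ and $\varphi=f(\Lambda)\delta_o$. Then $a\varphi=\tilde f(\Lambda)\delta_o$ for a real function $\tilde f$ with $|\tilde f-f|\le C\lambda^{-2}f$. In particular $a\varphi\in H^2(Y)$.
\end{lemma}

\begin{proof}
Write $\lambda^2=9+z^2$ and let $\Phi_z$ be the spherical function with eigenvalue $\rho^2+z^2$. As a function of $z$,
\[
f(z)=K^{2n}(9+z^2)^{-1/4}(K^2+9+z^2)^{-n}
\]
is a positive superposition of the heat multipliers $e^{-sz^2}$. Hence $\varphi\ge0$, and $\int\varphi\,\Phi_z$ converges absolutely to $f(z)$ for $|\Im z|<3$. We have $a\Phi_0\le C\Phi_{2i}$, and the recurrence for Gegenbauer functions reads
\[
a\,\Phi_z=\frac{z+i\rho}{2z}\,\Phi_{z+i}+\frac{z-i\rho}{2z}\,\Phi_{z-i}.
\]
So the spherical transform $\tilde f$ of $a\varphi$ satisfies
\[
\tilde f(z)-f(z)=\frac{f(z+i)+f(z-i)-2f(z)}2+\frac{i\rho}{2z}\bigl(f(z+i)-f(z-i)\bigr).
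\]
For real $z$, $|\eta|\le1$ and $j=1,2$ we have $|f^{(j)}(z+i\eta)|\le C\lambda^{-j}f(z)$. The last bracket vanishes at $z=0$, because $f$ is even. The estimate follows.
\end{proof}

\section{The Bergman projection of a half-space}

Let $\cS\subseteq L^2(D)$ be the closed subspace of weak solutions of $Hv=0$, with no boundary condition, and let $B$ be the orthogonal projection onto $\cS$. Fix smooth functions $\chi,\zeta$ of $t$ with values in $[0,1]$ such that $\chi=1$ for $t\le\frac12$, $\chi=0$ for $t\ge1$, $\zeta=0$ for $t\le\frac14$ and $\zeta=1$ for $t\ge\frac12$.

Give $(0,\infty)\times Y$ the product measure and define
\[
(Jf)(t)=(2\Lambda)^{1/2}e^{-t\Lambda}f,\qquad
(\Theta F)(t)=\int_0^\infty(2\Lambda)^{-1}e^{-|t-s|\Lambda}F(s)\,ds .
\]
Then $J\colon L^2(Y)\to L^2((0,\infty)\times Y)$ is an isometry and $\|\Lambda^2\Theta\|\le1$.

\begin{lemma}[Boundary values]\label{lem:boundary}
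Every $v\in\cS$ has boundary values $\gamma_0v\in H^{-1/2}(Y)$ and $\gamma_1v\in H^{-3/2}(Y)$. The operator
\[
T=(2\Lambda)^{-1/2}\gamma_0B\colon L^2(D)\to L^2(Y)
\]
is covariant, in particular bounded. There is a covariant $F\colon L^2(D)\to L^2((0,1)\times Y)$ such that for $v\in\cS$
\begin{align}
\gamma_1v&=-\Lambda\gamma_0v+\Lambda^{-1/2}Rv,& R&=2^{-1/2}J^*F,\label{eq:DN}\\
\chi v&=JTv+R_1v,& R_1&=\bigl(\Theta-J(2\Lambda)^{-2}J^*\bigr)F.\label{eq:Poisson}
\end{align}
For $v\in\cS$ and $\psi\in H^2(X)$ we have
\begin{equation}\label{eq:Green}
\langle v,H\psi\rangle_{L^2(D)}=\langle\gamma_0v,\gamma_1\psi\rangle-\langle\gamma_1v,\gamma_0\psi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
For $v\in\cS$ put $Fv=(-\partial_t^2+\Lambda^2)(\chi v)=-V\chi v-2\chi'\partial_tv-\chi''v$, and let $F$ vanish on $\cS^\perp$. It is bounded by~\eqref{eq:interior}. The function $\chi v-\Theta Fv$ is square-integrable and is annihilated by $-\partial_t^2+\Lambda^2$. By the spectral theorem it equals $Jf$ for some $f\in L^2(Y)$ with $\|f\|\le C\|v\|$. At $t=0$ the function $\Theta Fv$ has the value $(2\Lambda)^{-3/2}J^*Fv$, and its derivative is $\Lambda$ times this value. Hence $Tv=f+(2\Lambda)^{-2}J^*Fv$, and \eqref{eq:DN} and~\eqref{eq:Poisson} follow. Integration by parts in $t$ gives~\eqref{eq:Green} for $\psi\in C_c^\infty(X)$, and both sides are continuous on $H^2(X)$.
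\end{proof}

The main object of this paper is the positive covariant operator
\[
\Pi=TT^*\colon L^2(Y)\to L^2(Y).
\]
Let $\cS'$, $T'$ and $\Pi'$ be the corresponding objects for $D'$. Some element of $G$ preserves $Y$ and interchanges $D$ and $D'$. Hence all estimates hold for $D'$ too, with $\gamma_1$ replaced by $-\gamma_1$, and corresponding norms $\|\cdot\|_2$ agree.

\begin{lemma}\label{lem:deep}
We have $\|\zeta T^*\|_2<\infty$.
\end{lemma}

\begin{proof}
By~\eqref{eq:interior} we have $\|[H,\zeta]B\|_2<\infty$. For $v\in\cS$ the function $\zeta v$, extended by zero, lies in the domain of $H$, and
\[
\zeta v=P\zeta v+Q[H,\zeta]v .
\]
Since $1_DP\zeta v\in\cS$, we get $\|(1-B)\zeta B\|_2<\infty$. Since $\zeta v$ vanishes near $Y$, we have $\gamma_0P\zeta v=-\gamma_0Q[H,\zeta]v$. Therefore
\[
T\zeta B=\bigl(T1_D-(2\Lambda)^{-1/2}\gamma_0\bigr)Q[H,\zeta]B ,
\]
so $\|T\zeta B\|_2<\infty$. Now use $\zeta T^*=(T\zeta B)^*+(1-B)\zeta BT^*$.
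\end{proof}

\begin{theorem}[$\Pi$ is almost a projection]\label{the:idempotent}
For every covariant operator $Z$ on $L^2(Y)$ with $\|Z\|_2<\infty$ and every $K\ge1$,
\[
\bigl|\tau\bigl(Z^*(\Pi-\Pi^2)Z\bigr)\bigr|\le C\bigl(K^{m-2}\|Z\|^2+K^{-2}\|Z\|_2^2\bigr).
\]
\end{theorem}

\begin{proof}
Denote the bracket on the right by $\beta$. Splitting $1=1_{\le K}+1_{>K}$ and using~\eqref{eq:weyl}, we get for every covariant $S$ on $L^2(Y)$
\begin{equation}\label{eq:split}
\|\Lambda^{-1}SZ\|_2^2\le C\|S\|^2\beta .
\end{equation}
We have $\|1_{\le K}\Theta1_{\{t<1\}}\|_2^2\le\int_3^K\lambda^{-3}d\mu$ and $\|1_{>K}\Theta\|\le K^{-2}$. The same splitting, together with~\eqref{eq:split}, therefore gives $\|R_1T^*Z\|_2^2\le C\beta$.

By~\eqref{eq:ode} and~\eqref{eq:Poisson}, for $v\in\cS$
\[
\|v\|^2_{L^2(D)}-\|Tv\|^2=2\Re\langle Tv,J^*R_1v\rangle+\|R_1v\|^2+\|\tan t\cdot\chi v\|^2+\|(1-\chi^2)^{1/2}v\|^2_{L^2(D)} .
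\]
The operator $R_2=\Lambda^2J^*R_1$ is bounded, and the first term equals $2\Re\langle\Lambda^{-1}Tv,\Lambda^{-1}R_2v\rangle$. Since $\|tJf\|\le\|\Lambda^{-1}f\|$, the third term is at most $C(\|\Lambda^{-1}Tv\|^2+\|R_1v\|^2)$. Thus
\[
\bigl|\|v\|^2_{L^2(D)}-\|Tv\|^2\bigr|\le C\bigl(\|\Lambda^{-1}Tv\|^2+\|\Lambda^{-1}R_2v\|^2+\|R_1v\|^2+\|\zeta v\|^2_{L^2(D)}\bigr).
\]
Compose this inequality of quadratic forms with $T^*Z$ and take the trace. The first three terms contribute at most $C\beta$ by the estimates above. The last one contributes at most $C\|Z\|^2$ by Lemma~\ref{lem:deep}.
\end{proof}

\section{Lower bounds}

We record Cauchy data on $Y$ in the form
\[
U=(U^+,U^-),\qquad U^\pm=\Lambda^{1/2}(\Lambda\gamma_0\pm\gamma_1).
\]
The operator $UP\colon L^2(X)\to L^2(Y)^2$ is covariant. The next lemma produces many eigenfunctions whose Cauchy data have frequency about $K$.

\begin{lemma}\label{lem:count}
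There is $\varepsilon\in(0,1)$ such that for all large $K$ there is a covariant subspace $W\subseteq\cE$ with $\dim W\ge cK^m$, on which $U$ is injective and
\[
1_{<\varepsilon K}Uu=0,\qquad \|1_{>2K}Uu\|\le CK^{-3/2}\|Uu\| .
\]
\end{lemma}

\begin{proof}
Let $A\ge1$ be a constant to be chosen, and put $r=A/K$, $b=\pi/2-r$ and $\Sigma=\{|t|\le b-r\}$. We take $K$ so large that $r$ is small. Until $A$ is fixed, all constants are independent of it.

The numbers $\IE P(x,x)$ and $\IE\int_{B(x,1)}|P(x,y)|^2dy$ do not depend on $x\in X$. They are finite by~\eqref{eq:interior}, and positive since eigenfunctions are continuous and $\cE\ne0$. Both $\Sigma$ and the set of $x$ with $B(x,1)\subseteq\Sigma$ have volume comparable to $r^{-m}$ per unit area of $Y$. So $S=P1_\Sigma P$ satisfies $\tau(S)\le Cr^{-m}$ and $\tau(S^2)\ge cr^{-m}$. Let $W_0$ be the spectral subspace of $S$ for $[\varepsilon_0,1]$, where $\varepsilon_0>0$ is small and independent of $r$. Then
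\[
\dim W_0\ge\tau(S^2)-\varepsilon_0\tau(S)\ge cr^{-m},\qquad \|1_\Sigma u\|^2\ge\varepsilon_0\|u\|^2\quad\text{for }u\in W_0 .
\]

Let $u\in W_0$ be represented by $v$, and put
\[
I=\|\gamma_0u\|+K^{-1}\|\gamma_1u\|,\qquad \mathsf M=\max_{|t|\le b}e^{-K|t|}\|v(t)\| .
\]
Integrating the square of~\eqref{eq:interior} over $\{t=\pm b\}$ gives $\|v(\pm b)\|+r\|\partial_tv(\pm b)\|\le Cr^{1/2}\|u\|$. By~\eqref{eq:ode} we have $\varepsilon_0\|u\|^2\le Cr^{-1}e^{2K(b-r)}\mathsf M^2$. Together these yield
\begin{equation}\label{eq:end}
e^{-Kb}\bigl(\|v(\pm b)\|+K^{-1}\|\partial_tv(\pm b)\|\bigr)\le Ce^{-A}\mathsf M .
\end{equation}
Also $K^{-1}\int_{-b}^b\|V(t)\|_\infty\,dt\le C/A$.

Let $0\le t\le b$. The part $v_\ell=1_{\le K}v$ is given by
\[
v_\ell(t)=\cosh(t\Lambda)v_\ell(0)+\frac{\sinh(t\Lambda)}{\Lambda}\partial_tv_\ell(0)+\int_0^t\frac{\sinh((t-s)\Lambda)}\Lambda1_{\le K}Vv(s)\,ds .
\]
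As $\sinh(t\lambda)/\lambda\le e^{Kt}/K$ for $\lambda\le K$, we get $e^{-Kt}\|v_\ell(t)\|\le I+CA^{-1}\mathsf M$. For the remaining part write $v=(2\Lambda)^{-1}(z^++z^-)$ with $z^\pm=\Lambda v\pm\partial_tv$. Then
\begin{equation}\label{eq:Duhamel}
\begin{aligned}
z^-(t)&=e^{-t\Lambda}z^-(0)-\int_0^te^{-(t-s)\Lambda}Vv(s)\,ds,\\
z^+(t)&=e^{-(b-t)\Lambda}z^+(b)-\int_t^be^{-(s-t)\Lambda}Vv(s)\,ds .
\end{aligned}
\end{equation}
With~\eqref{eq:end} this gives $e^{-Kt}\|1_{>K}v(t)\|\le I+C(e^{-A}+A^{-1})\mathsf M$. The same estimates hold for $t\le0$. We now fix $A$ so large that they imply $\mathsf M\le4I$. In particular $U$ is injective on $W_0$.

Next apply $\Lambda^{1/2}1_{>2K}$ to the formula for $z^+(0)$ in~\eqref{eq:Duhamel}. The first term has norm at most $C\mathsf M$ by~\eqref{eq:end}, since $\lambda^{3/2}e^{-b\lambda}\le Ce^{-Kb}$ for $\lambda\ge2K$. In the integral write $e^{-s\Lambda}=e^{-s\Lambda/4}e^{-3s\Lambda/4}$ and use $\|\int_0^\infty\Lambda^{1/2}e^{-s\Lambda/4}f(s)\,ds\|^2\le2\int_0^\infty\|f(s)\|^2ds$. Its squared norm is then at most
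\[
2\mathsf M^2\int_0^be^{-Ks}\|V(s)\|_\infty^2\,ds\le C\mathsf M^2 .
\]
So $\|1_{>2K}U^+u\|\le CI$. The side $t\le0$ gives the same for $U^-$.

Finally let $W=\{u\in W_0\mid1_{<\varepsilon K}Uu=0\}$. By~\eqref{eq:rank} we have $\dim W\ge c(K/A)^m-C(\varepsilon K)^m$, which is at least $cK^m$ for small $\varepsilon$. On $W$ we have $I\le CK^{-3/2}\|Uu\|$.
\end{proof}

\begin{theorem}[Lower bounds]\label{the:lower}
Let $p$ be the spectral projection of $\Lambda$ for $[\varepsilon K,2K]$. For all large $K$,
\[
\|p(1-\Pi)\|_2^2\ge cK^m\qquad\text{and}\qquad\tau(p\,\Pi\,p)\ge cK^m .
\]
\end{theorem}

\begin{proof}
Let $u\in W$. By Lemma~\ref{lem:count} we have $\|pUu\|\ge\frac12\|Uu\|$ and $\|\Lambda^{-2}Uu\|\le CK^{-2}\|Uu\|$.

Apply~\eqref{eq:Green} with $\psi=u$ and insert~\eqref{eq:DN}. This gives $\sqrt2\,T^*U^+u=R^*\Lambda^{-1/2}\gamma_0u$, and hence $\|\Pi U^+u\|\le CK^{-2}\|Uu\|$. Likewise $\|\Pi'U^-u\|\le CK^{-2}\|Uu\|$. So $p(1-\Pi)\oplus p(1-\Pi')$ is bounded below by $\frac14$ on $\overline{UW}$. The first inequality follows from~\eqref{eq:rank}, \eqref{eq:below} and the symmetry between $D$ and $D'$.

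For the second one, apply~\eqref{eq:Green} with $v=1_Du$ and $\psi=Qf$, where $f\in L^2(X)$ is arbitrary. This gives
\[
\|(1-P)1_{D'}u\|=\|(1-P)1_Du\|\le C\|\Lambda^{-2}Uu\| .
\]
Put $v_1=1_DP1_{D'}u\in\cS$ and $v_2=1_{D'}P1_Du\in\cS'$. Then $\|v_1\|+\|v_2\|\le CK^{-2}\|Uu\|$. Since $u=P1_{D'}u+P1_Du$, we have $Uu=Uv_1+Uv_2$, so $u\mapsto(v_1,v_2)$ is injective on $W$. By~\eqref{eq:DN},
\[
\tfrac12\|Uu\|\le\|pUu\|\le CK^2\bigl(\|pTv_1\|+\|pT'v_2\|\bigr)+C\bigl(\|v_1\|+\|v_2\|\bigr).
\]
For large $K$ the last term can be absorbed on the left. We obtain $\|v_1\|+\|v_2\|\le C(\|pTv_1\|+\|pT'v_2\|)$. As before, this implies $\tau(p\,\Pi\,p)=\|pT\|_2^2\ge cK^m$.
\end{proof}

\section{Upper bounds}

In this section we bound commutators of $\Pi$. We begin with the inequality which comes from pushing $D$ into itself.

\begin{lemma}[Variation inequality]\label{lem:variation}
Let $\varphi$ be a function on $Y$, independent of $\omega$, with $a\varphi\in H^2(Y)$. Then
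\[
\IE\int_Ya\,|\Lambda^{1/2}\Pi\Lambda^{1/2}\varphi|^2\le\Re\,\IE\langle\Pi\Lambda^{1/2}\varphi,\Lambda^{3/2}a\varphi\rangle-\tfrac1{\sqrt2}\Re\,\IE\langle RT^*\Lambda^{1/2}\varphi,\Lambda^{-1/2}a\varphi\rangle .
\]
\end{lemma}

\begin{proof}
The functional $f\mapsto\int a|f|^2\in[0,\infty]$ is lower semicontinuous on distributions, and multiplication by $1/a$ is bounded on $H^2(Y)$. By Fatou's lemma we may therefore assume $\varphi\in C_c^\infty(Y)$.

Let $g_s\in G$ be the translation by $s$ along the geodesic which leaves $Y$ perpendicularly at $o$ and enters $D$. In the coordinates $(s,y)\mapsto g_sy$ the metric of $X$ is $a^2ds^2+g_Y$, we have $D=\{s>0\}$, and $Hu=0$ reads $\partial_s^2u=a^2qu-a\operatorname{div}(a\nabla u)$. Hence for $u\in\cS$ the function
\[
\ell_s(u)=\int_Yu(g_sy)\,\overline{\varphi(y)}\,dy
\]
of $s$ has norm at most $C\|u\|$ in $H^2(0,1)$. Formula~\eqref{eq:Green} characterizes the boundary values independently of coordinates, so $\ell_0(u)=\langle\gamma_0u,\varphi\rangle$ and $\ell_0'(u)=\langle\gamma_1u,a\varphi\rangle$. Let $u_s\in\cS$ be the vector representing $\ell_s$. Then $u_0=T^*(2\Lambda)^{1/2}\varphi$ and, uniformly in $\omega$,
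\begin{equation}\label{eq:taylor}
\|u_s-u_0\|\le Cs,\qquad\|u_s\|^2=\|u_0\|^2+2s\Re\langle\gamma_1u_0,a\varphi\rangle+O(s^{3/2}).
\end{equation}

Put $\kappa(\omega)=\|u_0\|^2$ and $I_s=\int_{D\setminus g_sD}|u_s|^2$. The restriction of $u_s\circ g_s$ to $D$ lies in $\cS_{g_{-s}\omega}$. Its squared norm is $\|u_s\|^2-I_s$, and $\ell_0$ takes the value $\|u_s\|^2$ on it. Thus $\|u_s\|^4\le\kappa(g_{-s}\omega)(\|u_s\|^2-I_s)$, which implies
\[
\|u_s\|^2+I_s\le\kappa(g_{-s}\omega).
\]
Since $g_{-s}$ preserves the measure on $\Omega$, we get $\IE I_s\le\IE(\|u_0\|^2-\|u_s\|^2)$.

By the Cauchy--Schwarz inequality,
\[
\frac1s\int_{D\setminus g_sD}|u_0|^2\ge\int_Ya(y)\,\Bigl|\frac1s\int_0^su_0(g_{s'}y)\,ds'\Bigr|^2dy,
\]
and the inner average tends to $\gamma_0u_0$ as a distribution when $s\to0$. With~\eqref{eq:taylor} this gives $\liminf_{s\to0}I_s/s\ge\int a|\gamma_0u_0|^2$. Fatou's lemma now yields
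\[
\IE\int_Ya\,|\gamma_0u_0|^2\le-2\Re\,\IE\langle\gamma_1u_0,a\varphi\rangle .
\]
Insert~\eqref{eq:DN} and $\gamma_0u_0=2\Lambda^{1/2}\Pi\Lambda^{1/2}\varphi$, and divide by $4$.
\end{proof}

Let $\nu$ be the joint spectral measure of $\Pi$ for left and right multiplication by $\Lambda$. It is the symmetric measure on $[3,\infty)^2$ given by $\nu(I\times I')=\|1_I(\Lambda)\Pi1_{I'}(\Lambda)\|_2^2$. Put
\[
\mathcal D=\iint(\lambda-\lambda')\bigl(h(\lambda')^2-h(\lambda)^2\bigr)\,d\nu(\lambda,\lambda').
\]
The integrand is non-negative because $h$ is decreasing. Let $S=\Lambda^{1/2}\Pi h$. This operator maps $L^2(Y)$ to $H^{-1/2}(Y)$ and has the kernel $S(\cdot,y)=\Lambda^{1/2}\Pi h\delta_y$.

\begin{lemma}\label{lem:key}
The kernel $S(\cdot,o)$ is almost surely a function, and
\[
\IE\int_Y\bigl(\cosh d(o,y)-1\bigr)\,|S(y,o)|^2\,dy+\tfrac12\mathcal D\le CK^{m-1}.
\]
\end{lemma}

\begin{proof}
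Apply Lemma~\ref{lem:variation} to the function $\varphi$ of Lemma~\ref{lem:cosh}, for which $\Lambda^{1/2}\varphi=h\delta_o$. By~\eqref{eq:diag},
\[
\IE\int_Ya\,|S(\cdot,o)|^2\le\tau(\Pi\Lambda h^2)+C\int\lambda^{-1}h^2\,d\mu\le\tau(\Pi\Lambda h^2)+CK^{m-1}.
\]
The operator $Z=\Lambda^{1/2}h$ satisfies $\|Z\|^2\le K$ and $\|Z\|_2^2\le CK^{m+1}$. So Theorem~\ref{the:idempotent} gives
\[
\tau(\Pi\Lambda h^2)\le\|\Pi Z\|_2^2+CK^{m-1}=\iint\lambda'h(\lambda')^2\,d\nu+CK^{m-1}.
\]
Subtract $\IE\int|S(\cdot,o)|^2=\iint\lambda\,h(\lambda')^2\,d\nu$, which is now known to be finite. By the symmetry of $\nu$ we have $\iint(\lambda-\lambda')h(\lambda')^2\,d\nu=\frac12\mathcal D$.
\end{proof}

We localize $\Pi$ at frequency $K$ by putting
\[
k=(\Lambda/K)^{1/2}h,\qquad M=k\,\Pi\,h,\qquad M_0=kh .
\]
Clearly $\|M\|\le C$ and $\|M\|_2+K^{-2}\|\Lambda^2M\|_2\le CK^{m/2}$.

\begin{theorem}[Upper bounds]\label{the:upper}
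Let $\phi\in C_c^\infty(Y)$. As $K\to\infty$ we have
\begin{enumerate}
\item $\IE\|[\phi,M]\|_{\HS}^2+K^{-4}\,\IE\|[\phi,\Lambda^2M]\|_{\HS}^2\le CK^{m-2}$;
\item $\|[\Lambda^2,M]\|_2^2\le CK^{m+2}$;
\item $\|(M-M_0)M\|_2^2=o(K^m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The function $\IE|S(x,y)|^2$ depends only on $d(x,y)$. Since $\phi$ is Lipschitz and compactly supported, Lemma~\ref{lem:key} gives $\IE\|[\phi,S]\|_{\HS}^2\le CK^{m-1}$. Let $w=(1+\Lambda^2/K^2)^{-1}$. For $j\ge1$,
\[
[\phi,w^jS]=w\,[\phi,w^{j-1}S]+K^{-2}w[\Lambda^2,\phi]\,1_{\supp\phi}\,w^jS .
\]
Here $\|w[\Lambda^2,\phi]\|\le CK$ and $\|w^jS\|_2^2\le CK^{m+1}$. By induction $\IE\|[\phi,w^jS]\|^2_{\HS}\le CK^{m-1}$ for $j\le n$. It remains to note that $M=K^{-1/2}w^nS$ and $K^{-2}\Lambda^2M=K^{-1/2}(w^{n-1}-w^n)S$.

(2) Put $x=\lambda/K$, $y=\lambda'/K$ and $\mathsf h(x)=(1+x^2)^{-n}$. For $x\ge y\ge0$ we have
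\[
\mathsf h(y)^2-\mathsf h(x)^2\ge\mathsf h(x)^2\,\mathsf h(y)^2(x^2-y^2)(1+x^2).
\]
Hence for all $x,y\ge0$
\[
(x^2-y^2)^2\,x\,\mathsf h(x)^2\,\mathsf h(y)^2\le2(x-y)\bigl(\mathsf h(y)^2-\mathsf h(x)^2\bigr).
\]
Integration against $\nu$ gives $\|[\Lambda^2,M]\|_2^2\le2K^3\mathcal D\le CK^{m+2}$.

(3) We have
\[
(M-M_0)M=k[\Pi,M_0]\,\Pi h-kM_0(\Pi-\Pi^2)h .
\]
Apply Theorem~\ref{the:idempotent} to $Z=h\pm(\Pi-\Pi^2)h$ and subtract the two traces. This gives $\|(\Pi-\Pi^2)h\|_2^2\le CK^{m-2}$. Next, $M_0=\mathsf g(\Lambda/K)$ with $\mathsf g(x)=x^{1/2}\mathsf h(x)^2$. The function $\mathsf g$ is continuous and vanishes at infinity, and $\mathsf h$ is strictly decreasing. So for every $\eta>0$ there is $C_\eta$ with
\[
(\mathsf g(x)-\mathsf g(y))^2\le\eta+C_\eta(x-y)\bigl(\mathsf h(y)^2-\mathsf h(x)^2\bigr).
\]
Since $\|k\|\le1$, we conclude $\|k[\Pi,M_0]\|_2^2\le\eta\|k\Pi\|_2^2+C_\eta K^{-1}\mathcal D\le C\eta K^m+CC_\eta K^{m-2}$.
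\end{proof}

\section{Proof of the main theorem}

We write $|N|_K=K^{-m/2}\|N\|_{\HS}$. By a \emph{bump function} we mean a function $0\le\psi\in C_c^\infty(Y)$ for which $\{\psi>0\}$ is a ball.

We use the model $Y=\{x\in\IR^m\mid x_m>0\}$, and identify $L^2(Y)$ with $L^2(Y,dx)$ by multiplication with $x_m^{-m/2}$. Then $\Lambda^2$ is $-x_m^2\Delta_x$ plus terms of lower order, where $\Delta_x$ is the Euclidean Laplacian. The \emph{symbol} of a Hilbert--Schmidt operator $N$ is
\[
\sigma(x,\xi)=\int N(x+z/2,x-z/2)\,e^{-iK\xi\cdot z}\,dz .
\]
We write $N=\operatorname{Op}(\sigma)$, and we have $\|\sigma\|_{L^2}=(2\pi)^{m/2}|N|_K$. We need two standard facts of semiclassical analysis, see~\cite{Zw}.
\begin{itemize}
\item[(a)] If $\sigma_K\to\sigma$ and $\sigma'_K\to\sigma'$ in $L^2$, and $b\in C_c^\infty(\IR^{2m})$, then
\[
(2\pi/K)^m\tr\bigl(\operatorname{Op}(b)\operatorname{Op}(\sigma_K')\operatorname{Op}(\sigma_K)\bigr)\to\textstyle\int b\,\sigma'\sigma .
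\]
For fixed Schwartz symbols this is the product formula. The general case follows because the left side is bounded by $C\|\sigma'_K\|_{L^2}\|\sigma_K\|_{L^2}$.
\item[(b)] The symbol of $\psi M_0\psi$ converges in $L^2$ to $\sigma_0=\psi(x)^2\mathsf g(x_m|\xi|)$, and $|[\psi,M_0]|_K\to0$. If $\mathsf g$ is replaced by a function in $C_c^\infty(0,\infty)$, this is the functional calculus. The claim follows by approximating $\mathsf g$, because $|\psi f(\Lambda)|_K^2=K^{-m}\|\psi\|^2\int|f|^2d\mu$.
\end{itemize}

\begin{lemma}[Local zero-one law]\label{lem:zero-one}
For every bump function $\psi$, the random variable
\[
\min\bigl\{|\psi M\psi|_K,\ |\psi(M-M_0)\psi|_K\bigr\}
\]
on $\Omega$ tends to $0$ in probability as $K\to\infty$.
\end{lemma}

\begin{proof}
Choose $\psi_1\in C_c^\infty(Y)$ equal to $1$ near $\supp\psi$, and let $\phi$ run through the functions $\psi,\psi_1,x_1\psi_1,\dots,x_m\psi_1$. Suppose that the claim is false. By Theorem~\ref{the:upper} and Markov's inequality there are a sequence $K\to\infty$ and points $\omega_K$ at which the minimum stays away from $0$, the numbers
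\[
|\phi M|_K,\quad K^{-2}|\phi\Lambda^2M|_K,\quad K|[\phi,M]|_K,\quad K^{-1}|[\phi,\Lambda^2M]|_K,\quad K^{-1}|\phi[\Lambda^2,M]|_K
\]
are bounded, and $|\psi(M-M_0)M|_K\to0$. We evaluate everything at $\omega_K$. Put $N=\psi M\psi$ and $N_0=\psi M_0\psi$, and let $\sigma_K$ be the symbol of $N$.

We first show that $(\sigma_K)$ is precompact in $L^2$. Caccioppoli's inequality, applied in each variable, shows that the first derivatives of the kernel $M(x,y)$ on $\supp\psi\times\supp\psi$ have $|\cdot|_K$-norm $O(K)$. Up to terms of this size, $(\Delta_y-\Delta_x)N$ equals
\[
\psi(x)\psi(y)\Bigl((x_m^{-2}-y_m^{-2})\,(\Lambda^2M)(x,y)+y_m^{-2}\,[\Lambda^2,M](x,y)\Bigr).
\]
This also has norm $O(K)$, because on $\supp\psi\times\supp\psi$ multiplying a kernel by $x_j-y_j$ amounts to taking the commutator with $x_j\psi_1$. For the same reason $|(x_j-y_j)N|_K=O(1/K)$. In terms of symbols, this says that
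\[
\sigma_K,\qquad|\xi|\sigma_K,\qquad\nabla_\xi\sigma_K,\qquad\xi\cdot\nabla_x\sigma_K
\]
are bounded in $L^2$. Let $\hat\sigma_K(\eta,\xi)$ be the unitary Fourier transform in $x$. Integration by parts gives
\[
|\eta|^2\int|\hat\sigma_K|^2\,d\xi=-2\Re\int(\eta\cdot\xi)\hat\sigma_K\;\overline{\eta\cdot\nabla_\xi\hat\sigma_K}\,d\xi .
\]
Hence $\iint|\eta||\hat\sigma_K|^2\le2\|\xi\cdot\nabla_x\sigma_K\|\,\|\nabla_\xi\sigma_K\|\le C$. So the $\sigma_K$ are bounded in $H^{1/2}(\IR^{2m})$. They vanish for $x$ outside a fixed compact set, and $|\xi|\sigma_K$ is bounded in $L^2$. By Rellich's theorem a subsequence converges in $L^2$ to some $\sigma$, and $\nabla_\xi\sigma$ and $\xi\cdot\nabla_x\sigma$ lie in $L^2$.

Next we identify $\sigma$. We have
\[
(N-N_0)N=\psi(M-M_0)M\psi^3+\psi(M-M_0)[\psi^2,M]\psi,
\]
so $|(N-N_0)N|_K\to0$. By (a) and (b) we get $(\sigma-\sigma_0)\sigma=0$. Thus $\sigma=e\,\sigma_0$ for a function $e$ with values in $\{0,1\}$. On $\{\psi>0\}\times(\IR^m\setminus0)$ the function $\sigma_0$ is smooth and positive, so $\nabla_\xi e$ and $\xi\cdot\nabla_xe$ are locally square-integrable there.

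A function in $H^1_{\mathrm{loc}}$ of a connected open set which takes only the values $0$ and $1$ is constant. Applying this in $\xi$ shows that $e$ depends only on $x$. Then $\nabla_xe$ is locally square-integrable, and applying it in $x$ shows that $e$ is constant. So $\sigma=0$ or $\sigma=\sigma_0$. Along the subsequence $|N|_K\to0$ or $|N-N_0|_K\to0$, contrary to the choice of $\omega_K$.
\end{proof}

\begin{theorem}[Zero-one law]\label{the:zero-one}
There are $e\in\{0,1\}$ and a sequence $K\to\infty$ along which $\|k(\Pi-e)h\|_2^2=o(K^m)$.
\end{theorem}

\begin{proof}
Fix a bump function $\psi_0$ and put $f_K(\omega)=|\psi_0M\psi_0|_K/|\psi_0M_0\psi_0|_K$. The denominator has a positive limit by (b), and the numerator is at most $C|\psi_0k|_K\le C$. By covariance, $f_K(l\omega)$ is the same quotient with $\psi_0$ replaced by $\psi_0\circ l$.

Let $L_0$ be as in Lemma~\ref{lem:gap}. Choose a bump function $\psi$ which equals $1$ on the supports of $\psi_0$ and of all $\psi_0\circ l$ with $l\in L_0$. Lemma~\ref{lem:zero-one} shows that, with probability tending to one, the numbers $f_K(\omega)$ and $f_K(l\omega)$ for $l\in L_0$ are either all close to $0$ or all close to $1$. By Lemma~\ref{lem:gap} we get $f_K-\IE f_K\to0$ in $L^2(\Omega)$. So along some sequence $f_K$ converges in probability to a constant $e\in\{0,1\}$.

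Along this sequence, Lemma~\ref{lem:zero-one} and bounded convergence give $\IE|\psi_0(M-eM_0)\psi_0|_K^2\to0$. By Theorem~\ref{the:upper}~(1) and (b) we may move the right factor $\psi_0$ to the left. Finally
\[
\IE\,|\psi_0^2(M-eM_0)|_K^2=K^{-m}\,\|k(\Pi-e)h\|_2^2\int_Y\psi_0^4 .\qedhere
\]
\end{proof}

\begin{remark}[The role of the hypotheses]
The assumption that $0$ is isolated, and not merely an eigenvalue, enters through the boundedness of $Q$ in Lemma~\ref{lem:deep} and in the second inequality of Theorem~\ref{the:lower}. The assumption $n\ge4$ is needed for~\eqref{eq:weyl}. That $H$ acts on scalar functions is used in Lemma~\ref{lem:zero-one}, since a matrix-valued symbol can be a smooth non-constant projection. This restriction is necessary: $0$ is an isolated eigenvalue of the Hodge Laplacian on $2$-forms on $\IH^4$, see~\cite{Do}.
\end{remark}

It remains to deduce the two statements of the introduction.

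\begin{proof}[Proof of Theorem~\ref{the:main}]
Suppose that the spectrum has an isolated point. After adding a constant to $q$ this point is $0$, so all the results above apply. Let $p$ be as in Theorem~\ref{the:lower}, and let $e$ and the sequence $K\to\infty$ be as in Theorem~\ref{the:zero-one}. On the range of $p$ the operators $k$ and $h$ are bounded below independently of $K$. Hence
\[
|\tau(p(\Pi-e)p)|\le\|p\|_2\,\|p(\Pi-e)p\|_2=o(K^m).
\]
If $e=0$, this contradicts the second inequality of Theorem~\ref{the:lower}. If $e=1$, then Theorem~\ref{the:idempotent} with $Z=p$ gives
\[
\|p(1-\Pi)\|_2^2=\tau\bigl(p(1-\Pi)p\bigr)-\tau\bigl(p(\Pi-\Pi^2)p\bigr)=o(K^m),
\]
which contradicts the first inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conformal}]
Let $g$ be $e^{2f}$ times the hyperbolic metric, and let $E\in\IR$. By the transformation law of the conformal Laplacian there is a bounded real periodic potential $q'$ with
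\[
-\Delta_g+q-E=e^{-(n+2)f/2}\,(-\Delta+q')\,e^{(n-2)f/2}.
\]
The two multiplication operators are automorphisms of $L^2(X)$ and of $H^2(X)$. A self-adjoint operator has $0$ as an isolated point of its spectrum if and only if its range is closed and its kernel is non-zero. By Theorem~\ref{the:main} this does not happen for $-\Delta+q'$. Hence $E$ is not an isolated point of the spectrum of $-\Delta_g+q$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).
\bibitem{Ao} K.~Aomoto, \emph{Point spectrum on a quasi homogeneous tree}, Pacific J. Math. 147 (1991).
\bibitem{Be} M.~B.~Bekka, \emph{On uniqueness of invariant means}, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{BS} S.~Bergman and M.~Schiffer, \emph{Kernel functions and elliptic differential equations in mathematical physics}, Academic Press, 1953.
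\bibitem{BK} J.~Bourgain and A.~Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. 194 (2013).
\bibitem{BrS} J.~Br\"uning and T.~Sunada, \emph{On the spectrum of periodic elliptic operators}, Nagoya Math. J. 126 (1992).
\bibitem{Com} A.~Comtet, \emph{On the Landau levels on the hyperbolic plane}, Ann. Physics 173 (1987).
\bibitem{Con} A.~Connes, \emph{Sur la th\'eorie non commutative de l'int\'egration}, in: Lecture Notes in Math. 725, Springer, 1979.
\bibitem{Cow} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in: Lecture Notes in Math. 739, Springer, 1979.
\bibitem{Do} H.~Donnelly, \emph{The differential form spectrum of hyperbolic space}, Manuscripta Math. 33 (1981).
\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).
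\bibitem{He} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. 84 (1982).
\bibitem{Ka} G.~G.~Kasparov, \emph{Lorentz groups: $K$-theory of unitary representations and crossed products}, Soviet Math. Dokl. 29 (1984).
\bibitem{KOS} T.~Kobayashi, K.~Ono and T.~Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. 1 (1989).
\bibitem{Ko} S.~Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic analysis, North-Holland, 1984.
\bibitem{Ku} P.~Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. 53 (2016).
\bibitem{Mo} C.~C.~Moore, \emph{Exponential decay of correlation coefficients for geodesic flows}, in: Group representations, ergodic theory, operator algebras, and mathematical physics, Springer, 1987.
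\bibitem{Na} A.~Nachmias, \emph{Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857 (2026).
\bibitem{Su} T.~Sunada, \emph{Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold}, Canad. J. Math. 44 (1992).
\bibitem{Th} L.~E.~Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973).
\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
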